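\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathbb{B}}
\newcommand\CP{\mathbb{CP}}
\newcommand\cO{\mathscr{O}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}

\begin{document}

\title{A universal family of Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq1$ we construct a Stein manifold of dimension $n+1$ with a
holomorphic submersion onto the disc whose fibres are, up to biholomorphism,
all the connected Stein manifolds of dimension $n$. Thus $n+1$ is the least
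dimension of a Stein manifold in which all of them embed properly; for
Euclidean targets and $n\geq2$ the least dimension is $[3n/2]+1$. We also
obtain a connected K\"ahler surface containing every Riemann surface, open or
compact, as a closed submanifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about Stein manifolds that contain, as closed complex
submanifolds, all connected Stein manifolds of a given dimension $n$. We ask
how small the dimension of such an ambient manifold can be. It turns out that
one extra dimension is enough, and that the submanifolds can all be taken among
the level sets of a single function. Let $\Delta$ denote the unit disc in $\C$.

\begin{thm}\label{main}
For every $n\geq1$ there exist a connected Stein manifold $X$ of dimension
$n+1$ and a surjective holomorphic submersion $h:X\to\Delta$ such that
\begin{enumerate}
\item every fibre of $h$ is a connected Stein manifold of dimension $n$;
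\item every connected Stein manifold of dimension $n$ is biholomorphic to a
fibre $h^{-1}(t)$.
\end{enumerate}
If $P\subset\Delta$ is a given nonempty compact set without isolated points,
$X$ and $h$ can be chosen so that (2) always holds with some $t\in P$.
\end{thm}

The dimension $n+1$ is optimal (Corollary~\ref{dimension}). When $n=1$ there
is a further result, which covers compact Riemann surfaces as well, in an
ambient surface that is K\"ahler instead of Stein (Theorem~\ref{surface}).
For $n\geq2$ compact manifolds cannot be included, as we show in
\S\ref{secex} by looking at abelian varieties.

Let us place these statements among the known embedding theorems. By the work
of Remmert, Bishop and Narasimhan, a Stein manifold of dimension $n$ embeds
properly in $\C^{2n+1}$. Eliashberg and Gromov \cite{EG} and Sch\"urmann
\cite{Sch} lowered the dimension to $[3n/2]+1$ for $n\geq2$. Examples of
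Forster \cite{Fo} show that no smaller Euclidean space will do. For $n=1$ it is
a long-standing question whether $\C^3$ can be replaced by $\C^2$. This is
known for large classes of open Riemann surfaces \cite{FW1,FW2}, and for every
topological type if the conformal structure may be changed \cite{AL}.

The question of which other Stein manifolds contain all Stein manifolds of
suitably low dimension is raised by Forstneri\v c in \cite[\S3.1]{F3}. Andrist
and Wold \cite{AW} for $n=1$, and Andrist, Forstneri\v c, Ritter and Wold
\cite{AFRW} in general, proved that every Stein manifold of dimension at least
$2n+1$ with the density property contains all those of dimension $n$.
Forster's lower bound comes from characteristic classes and uses the
triviality of the tangent bundle of the target, so it leaves open the least
dimension of a general target. As far as we know, no target of dimension less
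than $[3n/2]+1$, or less than $3$ when $n=1$, has appeared in the literature.
Theorem~\ref{main} determines the least dimension for every $n$.

The embedding theorems just quoted remove double points, by general position
or by the Oka principle, and need room to do so. We build the target instead.
The starting point is a stability property: a compact piece of a submanifold of
$\C^N$ embeds in every sufficiently close submanifold of the same dimension. It
follows that all Stein manifolds can be assembled from countably many pieces by
countably many gluing maps (\S\ref{secmod}). A closely related result, also
proved with holomorphic retractions, is Stout's theorem that Stein manifolds
are exhausted by Runge domains of affine algebraic manifolds
(\cite{Sto}, \cite[Theorem~1.6]{DLS}). The possible assemblies are the branches
of a countable tree. We represent this tree by nested discs in $\Delta$, much
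as one does in constructing universal sets in descriptive set theory \cite{Ke},
and glue products over these discs. The manifold so obtained need not be Stein.
The remaining work is to find in it a Stein open subset, of Hartogs type, which
contains the whole fibre over every infinite branch. Holomorphic families of
increasing unions whose fibres have a prescribed behaviour over certain sets of
parameters were constructed, for a different purpose, in \cite{F1}.

We stress that the complex structures of the embedded manifolds are not
deformed, and that nothing is assumed about their topology. On the other hand,
we do not control the topology of $X$, and $X$ is not an Oka manifold, since
$h$ is bounded. Our results do not decide the embedding problem for open
Riemann surfaces in $\C^2$.

\section{Preliminaries and notation}

Manifolds are Hausdorff and have a countable base. Riemann surfaces are
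connected. We write $B_r$ for the open ball of radius $r$ about the origin of
$\C^N$, $\B$ for the unit ball of $\C^n$, and $\Delta(a,r)$ for the open disc
of centre $a$ and radius $r$. We abbreviate plurisubharmonic to psh. A
continuous function $\tau$ is \emph{strictly psh} if near each point, in local
coordinates, $\tau-\varepsilon|z|^2$ is psh for some $\varepsilon>0$. The
maximum of two such functions is again strictly psh.

\subsection{Runge open sets}
An open subset $U$ of a Stein manifold $Y$ is \emph{Runge} if it is Stein and
$\cO(Y)$ has dense image in $\cO(U)$. Equivalently, $U$ contains the
$\cO(Y)$-hull of each of its compact subsets. In that case compact
$\cO(U)$-convex sets are $\cO(Y)$-convex. Being Runge is a transitive relation,
and the components of a Runge open set are Runge. We use the following
classical facts (see \cite[Chapter~5]{Ho}, \cite{Na},
\cite[Chapter~2]{F2}).

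\begin{itemize}
\item[(R1)] If $\tau$ is a continuous psh function on a Stein manifold $Y$,
then $\{\tau<c\}$ is Runge in $Y$. If $\tau$ is also an exhaustion, then
$\{\tau\leq c\}$ is $\cO(Y)$-convex.
\item[(R2)] If $K$ is a compact $\cO(Y)$-convex subset of a Stein manifold $Y$
and $U$ is an open neighbourhood of $K$, there is a smooth strictly psh
exhaustion of $Y$ which is negative on $K$ and positive on $Y\setminus U$
\cite[Theorem~5.1.6]{Ho}.
\item[(R3)] A complex manifold with a continuous strictly psh exhaustion is
Stein \cite{Na}.
\item[(R4)] A complex manifold which is the union of an increasing sequence of
Stein open subsets, each Runge in the next, is Stein \cite{Ste}.
\end{itemize}

\subsection{Direct limits}\label{sublim}
An injective holomorphic map between complex manifolds of the same dimension is
a biholomorphism onto an open set. Hence a sequence of such maps
$\varphi_k:D_k\to D_{k+1}$ has a direct limit $\varinjlim D_k$, which is a
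complex manifold. To identify it with a manifold $S$ of the same dimension, it
suffices to give injective holomorphic maps $\psi_k:D_k\to S$ with
\begin{equation}\label{elim}
\psi_{k+1}\circ\varphi_k=\psi_k,\qquad {\bigcup}_k\psi_k(D_k)=S.
\end{equation}

\begin{defn}
A \emph{step} is an injective holomorphic map $\varphi:D\to D'$ between
connected Stein manifolds of dimension $n$ whose image is relatively compact
and Runge in $D'$.
\end{defn}

\subsection{Maps close to the identity}
Spaces of holomorphic maps between manifolds carry the compact-open topology.
They are metrizable and separable, and therefore each of their subsets has a
countable dense subset.

\begin{lem}\label{near}
Let $S$ be a complex submanifold of $\C^N$, $\Omega$ an open subset of $S$,
$K\subset\Omega$ a compact set and $\eta>0$. Let $f_\nu:\Omega\to\C^N$ be
holomorphic maps converging locally uniformly to the inclusion. Then, for all
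large $\nu$,
\begin{enumerate}
\item $|f_\nu(x)-f_\nu(y)|\geq(1-\eta)|x-y|$ for all $x,y\in K$;
\item $K\subset f_\nu(\Omega)$, provided that the $f_\nu$ take values in $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The maps $g_\nu(x)=f_\nu(x)-x$ tend to $0$ locally uniformly, together with
their first derivatives. Cover $K$ by finitely many small coordinate balls,
relatively compact in $\Omega$, on which the coordinate distance is comparable
with the distance of $\C^N$. There is $\delta>0$ such that any two points
$x,y\in K$ with $|x-y|<\delta$ lie in one of these balls. For such pairs and
large $\nu$, the mean value inequality gives
$|g_\nu(x)-g_\nu(y)|\leq\eta|x-y|$. For the other pairs this holds as soon as
$2\sup_K|g_\nu|\leq\eta\delta$. This proves (1). Statement (2) is the inverse
function theorem for maps $C^1$-close to the identity, applied in the same
balls.
\end{proof}

\section{Countable systems of models}\label{secmod}

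Fix $n\geq1$ and put $N=2n+1$. Every Stein manifold of dimension $n$ can be
regarded as a closed submanifold of $\C^N$.

\begin{lem}\label{models}
There is a countable family $\cD$ of connected Stein manifolds of dimension $n$
with the following property. Every compact subset $K$ of a connected Stein
manifold $S$ of dimension $n$ lies in a relatively compact Runge open subset of
$S$ which is biholomorphic to a member of $\cD$.
\end{lem}

\begin{proof}
Let $U\subset\C^N$ be a finite union of balls with rational centres and radii.
Denote by $\cR(U)$ the set of holomorphic maps $U\to\C^N$ whose image is
contained in some closed $n$-dimensional complex submanifold of $\C^N$. Choose
a countable dense subset $\cR_0(U)$ of $\cR(U)$. For each $f\in\cR_0(U)$ choose
one such submanifold $Y_f$ containing $f(U)$. Let $\cD$ consist of the
components of the manifolds $Y_f\cap B_r$, for all $U$, all $f\in\cR_0(U)$ and
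all positive integers $r$.

Now let $S\subset\C^N$ and $K$ be given. After enlarging $K$, we may assume
that it is connected. Take an integer $r$ with $K\subset B_{r-1}$. By the
theorem of Docquier and Grauert (\cite{DG}; see also \cite[Lemma~2.1]{DLS}),
there is a holomorphic retraction of a neighbourhood of $S$ onto $S$. Choose
$U$ as above, contained in that neighbourhood and containing
$S\cap\overline B_{r+1}$. The restriction of the retraction to $U$ belongs to
$\cR(U)$. By Lemma~\ref{near}, there is therefore $f\in\cR_0(U)$ which is
injective on $S\cap\overline B_{r+1}$ and satisfies $|f(x)-x|<1/2$ there. Set
\[
W=\{x\in S\cap B_{r+1}\mid |f(x)|<r\}.
\]
Then $K\subset W\subset B_{r+1/2}$. By (R1), $W$ is Runge in $S\cap B_{r+1}$,
which is Runge in $S$. The map $f$ is a biholomorphism of $W$ onto an open
subset of $Y_f\cap B_r$. This subset is also closed in $Y_f\cap B_r$, because
\[
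f(W)=f(S\cap\overline B_{r+1/2})\cap B_r .
\]
Hence the component of $W$ containing $K$ is mapped onto a member of~$\cD$.
\end{proof}

From now on we fix such a family $\cD$ and add the ball $\B$ to it. For each
pair $D,D'\in\cD$ we choose a countable dense subset of the set of all steps
$D\to D'$. Let $\cE$ be the union of these subsets. It is countable.

\begin{prop}\label{limit}
Every connected Stein manifold $S$ of dimension $n$ is biholomorphic to the
direct limit of a sequence
\[
\B=D_0\xrightarrow{\;\varphi_0\;}D_1\xrightarrow{\;\varphi_1\;}D_2
\xrightarrow{\;\varphi_2\;}\cdots,\qquad D_k\in\cD,\quad\varphi_k\in\cE.
\]
\end{prop}

\begin{proof}
We regard $S$ as a closed submanifold of $\C^N$. Take $p\in S$ and a
holomorphic map $g:S\to\C^n$ which vanishes at $p$ and is biholomorphic near
$p$. For small $\varepsilon$, the component $D_0$ of $\{|g|<\varepsilon\}$
containing $p$ is a relatively compact Runge subset of $S$ biholomorphic to
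$\B$. By Lemma~\ref{models} there is an exhaustion
$D_0\Subset D_1\Subset\cdots$ of $S$ by Runge open sets, each of which we
identify with a member of $\cD$. The inclusion $D_k\subset D_{k+1}$ is a step,
and so it is a limit of elements of $\cE$.

Choose any $\varphi_0:D_0\to D_1$ in $\cE$. If $k\geq1$ and $\varphi_{k-1}$ has
been chosen, the set
\[
A_k=\overline{D_{k-1}}\cup\overline{\varphi_{k-1}(D_{k-1})}
\]
is a compact subset of $D_k$. By Lemma~\ref{near} we can choose
$\varphi_k:D_k\to D_{k+1}$ in $\cE$ so that, for all $x,y\in A_k$,
\begin{equation}\label{eclose}
|\varphi_k(x)-x|\leq2^{-k},\qquad
|\varphi_k(x)-\varphi_k(y)|\geq(1-2^{-k})|x-y|.
\end{equation}

We now pass to the limit in the usual way for compositions of maps close to the
identity (cf.\ \cite[Chapter~4]{F2}). For $m>k$, the map
$\varphi_{m-1}\circ\cdots\circ\varphi_k$ sends all of $D_k$ into $A_m$. By the
first inequality in \eqref{eclose}, these maps converge uniformly on $D_k$, as
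$m\to\infty$, to a holomorphic map $\psi_k$. It takes values in $S$, since $S$
is closed, and $\psi_{k+1}\circ\varphi_k=\psi_k$. By the second inequality,
\[
|\psi_k(x)-\psi_k(y)|\geq|\varphi_k(x)-\varphi_k(y)|\prod_{m>k}(1-2^{-m}),
\qquad x,y\in D_k,
\]
so $\psi_k$ is injective. Finally, $|\psi_k(x)-x|\leq2^{1-k}$ on $D_{k-1}$.
Thus, on each fixed $D_j$, the maps $\psi_k$ converge to the inclusion. By
Lemma~\ref{near}(2), every point of $S$ lies in $\psi_k(D_k)$ for large $k$.
We have verified \eqref{elim}.
\end{proof}

\section{An example}\label{secex}

Proposition~\ref{limit} has no counterpart for compact manifolds. In fact, if
$n\geq2$, no complex manifold of dimension $n+1$ contains all projective
manifolds of dimension $n$. This section is not used in the rest of the paper.

Let $\mathfrak H_n$ be the Siegel upper half space. For
$\sigma\in\mathfrak H_n$, put $A_\sigma=\C^n/(\Z^n+\sigma\Z^n)$.

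\begin{prop}\label{abelian}
Let $n\geq2$ and let $Z$ be any complex manifold of dimension $n+1$. For almost
every $\sigma\in\mathfrak H_n$, the abelian variety $A_\sigma$ has no
holomorphic embedding in $Z$.
\end{prop}

\begin{proof}
Let $A\subset Z$ be a simple abelian variety of dimension $n$, with normal
bundle $L$. Consider the connecting homomorphism
$\kappa:H^0(A,L)\to H^1(A,T_A)$ of the sequence
\begin{equation}\label{enormal}
0\longrightarrow T_A\longrightarrow T_Z|_A\longrightarrow L\longrightarrow0.
\end{equation}
We claim that $\kappa$ has rank at most $1$. This is clear if
$\dim H^0(A,L)\leq1$. Otherwise $L$ is the bundle of a nonzero effective
divisor, and it is ample because $A$ is simple \cite[\S6]{Mu}. Since $T_A$ is
trivial and $n\geq2$, the Kodaira vanishing theorem gives
$H^1(A,T_A\otimes L^{-1})=0$. Then \eqref{enormal} splits and $\kappa=0$.

By a theorem of Fujiki \cite{Fu}, the Douady space of compact subspaces of $Z$
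has a countable base. The points representing $n$-dimensional complex tori form
an open subset of it. This subset is the union of countably many simply
connected, locally closed complex manifolds $T$. A marking of the first
cohomology of the family over $T$ defines a holomorphic period map $\pi_T$ from
$T$ to the Grassmannian of $n$-planes in $\C^{2n}$. The differential of $\pi_T$
factors through the Kodaira--Spencer map, and hence through the connecting
homomorphism of the normal sequence.

By the claim, the analytic set $T'=\{\operatorname{rank}d\pi_T\leq1\}$ contains
all points of $T$ that represent simple abelian varieties. Decompose $T'$ into
countably many submanifolds on each of which the restriction of $\pi_T$ has
constant rank. We see that $\pi_T(T')$ is a countable union of points and
locally closed complex curves.

Regard $\mathfrak H_n$ as a submanifold of the Grassmannian. If $A_\sigma$ is
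simple and embeds in $Z$, then $\sigma$ lies in a $GL(2n,\Z)$-translate of one
of the sets $\pi_T(T')$. As $\dim_\C\mathfrak H_n\geq3$, such $\sigma$ form a
null set. The $\sigma$ for which $A_\sigma$ is not simple lie in a countable
union of proper analytic subsets, which is also a null set.
\end{proof}

\section{Plurisubharmonic exhaustions}

Let $D$ be a connected Stein manifold with a base point $o$. We call a function
$\tau:D\to[0,\infty)$ \emph{admissible} if it is a continuous strictly psh
exhaustion and $\tau(o)=0$.

\subsection{Connected sublevel sets}
The sublevel sets of an admissible function may be disconnected. To obtain
connected fibres in Theorem~\ref{main}, we use the function
\[
\tau^*(x)=\inf_\gamma\,\max_\gamma\tau,
\]
where $\gamma$ runs over the paths from $o$ to $x$ in $D$.

\begin{lem}\label{fill}
If $\tau$ is admissible, then $\tau^*$ is a continuous psh exhaustion of $D$,
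with $\tau^*\geq\tau$ and $\tau^*(o)=0$. For every $c>0$, the set
$\{\tau^*<c\}$ is the component of $\{\tau<c\}$ containing $o$.
\end{lem}

\begin{proof}
Only continuity and plurisubharmonicity are not immediate from the definition.
If $x$ and $y$ lie in a connected open set $V$, concatenation of paths gives
\begin{equation}\label{epath}
\tau^*(y)\leq\max\{\tau^*(x),\ {\sup}_V\tau\}.
\end{equation}
Since $\tau^*\geq\tau$, it follows that
$|\tau^*(x)-\tau^*(y)|\leq\sup_V\tau-\inf_V\tau$. Hence $\tau^*$ is continuous.

If $\tau^*(x)>\tau(x)$, choose a connected neighbourhood $V$ of $x$ with
$\sup_V\tau<\inf_V\tau^*$. By \eqref{epath}, $\tau^*$ is constant on $V$. If
$\tau^*(x)=\tau(x)$, the sub-mean value inequalities for $\tau$ at $x$ imply
those for $\tau^*$, because $\tau^*\geq\tau$. In both cases $\tau^*$ satisfies
the sub-mean value inequality on all small circles centred at $x$ in the
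complex lines of a chart. Therefore it is psh.
\end{proof}

\subsection{Extension along a step}

\begin{lem}\label{extend}
Let $\varphi:D\to D'$ be a step, $\tau$ an admissible function on $(D,o)$, and
$c>0$. There is an admissible function $\tau'$ on $(D',\varphi(o))$ such that,
with $G=\{\tau^*<c\}$,
\[
\varphi(G)=\{(\tau')^*<c\},\qquad
\tau'\circ\varphi=\tau\ \text{ and }\ (\tau')^*\circ\varphi=\tau^*\ \text{ on }G.
\]
\end{lem}

\begin{proof}
Identify $D$ with its image. The compact set $K=\{\tau\leq c\}$ is
$\cO(D)$-convex by (R1), and hence $\cO(D')$-convex. By (R2) there is a smooth
strictly psh exhaustion $\psi$ of $D'$ which is negative on $K$ and positive on
$D'\setminus\{\tau<c+1\}$. It attains a positive minimum on the latter set.
After multiplying $\psi$ by a constant, we may assume that $\psi>c+2$ there.
Define
\[
\tau'=\begin{cases}
\max\{\tau,\psi\}&\text{on }\{\tau<c+2\},\\
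\psi&\text{on }D'\setminus\{\tau\leq c+1\}.
\end{cases}
\]
The two open sets cover $D'$, and the two expressions agree on their
intersection. Thus $\tau'$ is a continuous strictly psh exhaustion. It equals
$\tau$ on $K$ and is greater than $c$ outside $K$. In particular it is
admissible, and $\{\tau'<b\}=\{\tau<b\}$ for $0<b\leq c$. By Lemma~\ref{fill},
also $\{(\tau')^*<b\}=\{\tau^*<b\}$ for these $b$. The statement follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The tree of models}
Let $\cT$ be the set of finite sequences
$\B=D_0\to D_1\to\cdots\to D_k$ of maps in $\cE$. It is a countably infinite
tree. Its root is the sequence with $k=0$, and the children of a vertex are
obtained by appending one map. For $v\in\cT$, let $D_v$ be the last manifold of
the sequence. If $w$ is a child of $v$, let $\varphi_w:D_v\to D_w$ be the
appended map.

By induction on the length, we attach to each vertex $v$ a base point of $D_v$,
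an admissible function $\tau_v$ and a number $c_v>0$, and we put
\[
\rho_v=\tau_v^*,\qquad G_v=\{\rho_v<c_v\}\subset D_v.
\]
For the root we take the origin of $\B$, the function $-\log(1-|z|^2)$ and the
number $2$. If $w$ is a child of $v$, we obtain the base point and $\tau_w$ by
applying Lemma~\ref{extend} to $\varphi_w$, $\tau_v$ and $c_v$. Thus
\begin{equation}\label{ecompat}
\begin{gathered}
\varphi_w(G_v)=\{\rho_w<c_v\},\\
\tau_w\circ\varphi_w=\tau_v\ \text{ and }\ \rho_w\circ\varphi_w=\rho_v
\ \text{ on }G_v.
\end{gathered}
\end{equation}
Since $\varphi_w(D_v)$ is relatively compact in $D_w$, we can then choose $c_w$
so large that
\begin{equation}\label{elarge}
c_w\geq c_v+1,\qquad\varphi_w(D_v)\subset G_w.
\end{equation}

\subsection{Discs and weights}
Fix a set $P$ as in Theorem~\ref{main}. Enumerate the vertices as
$v_0,v_1,v_2,\dots$ in such a way that each vertex comes before its children.
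In particular $v_0$ is the root.

\begin{lem}\label{discs}
There are open discs $\Delta_v$, $v\in\cT$, with $\Delta_{v_0}=\Delta$, and
continuous subharmonic functions $-1=u_0\geq u_1\geq u_2\geq\cdots$ on $\Delta$
with the following properties.
\begin{enumerate}
\item The discs of the children of $v$ are pairwise disjoint, and their
closures lie in $\Delta_v$.
\item For $j\geq1$, the disc $\Delta_{v_j}$ has its centre in $P$ and radius at
most~$2^{-j}$.
\item For $j\geq1$, we have $u_j=u_{j-1}-1$ on the disc of every child
of~$v_j$.
\item For $j\geq0$, we have $-u_j\leq\gamma_j-2^{-j}$ on $\Delta$, where
\[
\gamma_j(t)=\max\{c_{v_i}\mid i\leq j,\ t\in\Delta_{v_i}\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction on $j$. Together with $\Delta_v$ we choose a concentric
disc $\Delta'_v\subset\Delta_v$, which will contain the discs of the children
of $v$. Let $O_v$ be the open set obtained by removing from $\Delta'_v$ the
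closed discs of those children of $v$ that have already been treated. At every
stage we keep the condition $O_v\cap P\neq\emptyset$. We start with
$\Delta'_{v_0}=\Delta$ and $u_0=-1$. Then (4) holds for $j=0$, since
$c_{v_0}=2$.

Let $j\geq1$, put $w=v_j$, and let $v$ be the parent of $w$. As $P$ has no
isolated points, $O_v\cap P$ contains two distinct points $a$ and $a'$. Choose
$0<r\leq2^{-j}$ so that the closure of $\Delta_w=\Delta(a,r)$ lies in
$O_v\setminus\{a'\}$. Next choose $\varepsilon>0$ with
$\varepsilon\log(2/r)\leq2^{-j}$, and set
\[
g(t)=\max\Big\{\varepsilon\log\frac{|t-a|}{2},\,-1\Big\},\qquad
u_j=u_{j-1}+g.
\]
The function $g$ is continuous and subharmonic. We have $-1\leq g\leq0$ on
$\Delta$ and $g\geq-2^{-j}$ outside $\Delta_w$. Let $\Delta'_w\subset\Delta_w$
be a disc centred at $a$ on which $g=-1$. These choices ensure (1), (2) and
(3). The new sets $O_v$ and $O_w$ contain $a'$ and $a$ respectively.

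It remains to check (4). Outside $\Delta_w$ we have $\gamma_j=\gamma_{j-1}$,
and
\[
-u_j\leq\gamma_{j-1}-2^{1-j}+2^{-j}=\gamma_j-2^{-j}.
\]
By (1), the only vertices among $v_0,\dots,v_{j-1}$ whose discs meet $\Delta_w$
are the ancestors of $w$. Hence $\gamma_{j-1}=c_v$ and $\gamma_j=c_w$ on
$\Delta_w$. There \eqref{elarge} gives
\[
-u_j\leq c_v-2^{1-j}+1\leq c_w-2^{-j}.\qedhere
\]
\end{proof}

\subsection{The manifold $X$}
Take the disjoint union of the products $E_v=\Delta_v\times G_v$. Whenever $w$
is a child of $v$, identify
\[
(t,x)\in E_v\quad\text{with}\quad(t,\varphi_w(x))\in E_w,
\qquad t\in\Delta_w,\ x\in G_v.
\]
Let $E$ be the quotient, and $h:E\to\Delta$ the map induced by the first
projections.

By Lemma~\ref{discs}(1), the vertices whose discs contain a given point $t$
form a finite or infinite path issuing from the root. The fibre of $E$ over $t$
is the increasing union of the $G_v$ along that path. It follows that each
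$E_v$ embeds as an open subset of $E$, and that any two points of the same
fibre lie in a common $E_v$. Points of different fibres are separated by $h$.
So $E$ is Hausdorff. As $\cT$ is countable, $E$ is a complex manifold of
dimension $n+1$, and $h$ is a holomorphic submersion.

By \eqref{ecompat}, the functions $\tau_v$ and $\rho_v$ define continuous
nonnegative psh functions $\tau$ and $\rho$ on $E$. Moreover,
\begin{equation}\label{echart}
E_v=\{p\in E\mid h(p)\in\Delta_v,\ \rho(p)<c_v\}.
\end{equation}
Indeed, let $p$ belong to the right hand side, say $p\in E_w$. Then $v$ and $w$
lie on the same path. If $w$ is $v$ or an ancestor of $v$, then $p\in E_v$ by
the definition of the gluing. If $w$ is a descendant of $v$, we reach the same
conclusion by applying repeatedly the first equality in \eqref{ecompat}.

We define
\[
X_j=\{p\in E\mid\rho(p)+u_j(h(p))<0\},\qquad X={\bigcup}_{j\geq0}X_j,
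\]
and we keep the letter $h$ for the restriction of $h$ to $X$. The sets $X_j$
are open and increase with $j$.

\begin{prop}\label{stein}
The manifold $X$ is Stein.
\end{prop}

\begin{proof}
Fix $j$. We show first that $h$ is proper on the closed subset
$F_j=\{\rho+u_j\circ h\leq0\}$ of $E$. Let $t_0\in\Delta$. By
Lemma~\ref{discs}(4), there is a vertex $v$ with $t_0\in\Delta_v$ and
$-u_j(t_0)<c_v$. Since $u_j$ is continuous, there are a closed disc
$Q\subset\Delta_v$ centred at $t_0$ and a number $c<c_v$ with $-u_j\leq c$ on
$Q$. By \eqref{echart}, the part of $F_j$ over $Q$ is a closed subset of the
compact set $Q\times\{\rho_v\leq c\}\subset E_v$. This proves properness.

Consider on $X_j$ the continuous function
\[
\Phi_j=\tau-\log(1-|h|^2)-\frac1{\rho+u_j\circ h}.
\]
It is a sum of three nonnegative terms. The sum of the first two is strictly
psh on each product $E_v$. The third is psh, because $s\mapsto-1/s$ is convex
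and increasing for $s<0$. For $A>0$, the set $\{\Phi_j\leq A\}$ is a closed
subset of
\[
\{p\in E\mid|h(p)|^2\leq1-e^{-A},\ \rho(p)+u_j(h(p))\leq-1/A\},
\]
which is a compact subset of $X_j$ by the first part of the proof. Thus
$\Phi_j$ is a continuous strictly psh exhaustion, and $X_j$ is Stein by (R3).

Finally, $X_j$ is the subset of $X_{j+1}$ where the continuous psh function
$\rho+u_j\circ h$ is negative. By (R1) it is Runge in $X_{j+1}$. By (R4), $X$
is Stein.
\end{proof}

\subsection{The fibres}
Since $\rho$ vanishes on $\Delta\times\{0\}\subset E_{v_0}$, this section of
$h$ is contained in $X_0$. Hence $h:X\to\Delta$ is surjective. The fibre of $X$
over $t$ is the union of the sets
\[
\{x\in D_v\mid\rho_v(x)<\min(c_v,-u_j(t))\},
\]
taken over all $j$ and all $v$ with $t\in\Delta_v$. By Lemma~\ref{fill} these
sets are connected, and they all contain the point of the section over $t$. So
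the fibres of $X$, and $X$ itself, are connected. The fibres are Stein, being
closed submanifolds of $X$. This proves (1) of Theorem~\ref{main}.

Let now $S$ be any connected Stein manifold of dimension $n$, and write
$S\simeq\varinjlim D_k$ as in Proposition~\ref{limit}. The initial segments
$w_0,w_1,\dots$ of this sequence form an infinite branch of $\cT$. By
Lemma~\ref{discs}(1) and (2), the discs $\Delta_{w_k}$ have exactly one common
point $t$. It is the limit of their centres, so $t\in P$. By
Lemma~\ref{discs}(3), we have $u_j(t)=u_{j-1}(t)-1$ for infinitely many $j$.
Hence $u_j(t)\to-\infty$, and $X$ contains the whole fibre of $E$ over $t$.
That fibre is $\varinjlim G_{w_k}$. By \eqref{elarge},
\[
G_{w_k}\subset D_k,\qquad\varphi_k(D_k)\subset G_{w_{k+1}},
\]
and therefore
\[
h^{-1}(t)=\varinjlim G_{w_k}=\varinjlim D_k\simeq S.
\]
The proof of Theorem~\ref{main} is complete.\qed

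\subsection{Some consequences}

\begin{cor}\label{dimension}
For every $n\geq1$, the least dimension of a Stein manifold in which all
connected Stein manifolds of dimension $n$ embed properly and holomorphically
is $n+1$.
\end{cor}

\begin{proof}
In view of Theorem~\ref{main}, we only have to exclude dimension $n$. The
closed connected $n$-dimensional submanifolds of an $n$-dimensional manifold
are its components, and there are countably many of these. But the products
$A\times\C^{n-1}$, with $A=\{1<|z|<R\}$ and $1<R<\infty$, are pairwise
inequivalent. Indeed, by Liouville's theorem, a biholomorphism between two of
them induces one between the annuli.
\end{proof}

\begin{cor}
Let $n\geq1$.
\begin{enumerate}
\item Some Stein manifold of dimension $n+1$ contains a closed real analytic
Levi-flat hypersurface which has every connected Stein manifold of dimension
$n$ as a leaf.
\item With $m=[3(n+1)/2]+1$, there is an entire map from $\C^m$ to a Euclidean
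space which has every connected Stein manifold of dimension $n$ as a level set.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $P=[-1/2,1/2]$ and the hypersurface $\{\operatorname{Im}h=0\}$
of $X$. For (2), embed $X$ properly in $\C^m$ by \cite{EG,Sch}. Like every
closed analytic subset of $\C^m$, it is the common zero set of finitely many
entire functions $f_1,\dots,f_q$. By Cartan's theorem $h$ extends to an entire
function $H$. The map $(f_1,\dots,f_q,H)$ has the required property.
\end{proof}

\subsection{Riemann surfaces}
For $n=1$ the obstruction of \S\ref{secex} disappears, and we obtain the
following statement.

\begin{thm}\label{surface}
There is a connected K\"ahler surface which contains every Riemann surface,
open or compact, as a closed complex submanifold.
\end{thm}

The surface we construct is not compact. The situation is different in
projective geometry: by Harris and Mumford \cite{HM}, a general curve of large
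odd genus cannot move in a linear system on a non-ruled projective surface.

Let $a=(a_1,\dots,a_b)\in\C^b$ have distinct coordinates. By an
\emph{$a$-cover} we mean a nonconstant holomorphic map $f:C\to\CP^1$ from a
compact Riemann surface whose critical values are among the $a_j$.

\begin{lem}\label{covers}
Given $a$ and $d\geq1$, there are a neighbourhood $U$ of $a$ and finitely many
connected noncompact K\"ahler surfaces $Z_i$, with compact subsets
$F_i\subset Z_i$, having the following property. If $a'\in U$, the source of
every $a'$-cover of degree $d$ embeds holomorphically in some $Z_i$, with image
in $F_i$.
\end{lem}

\begin{proof}
Choose $\delta>0$ so that the closed discs $\overline\Delta(a_j,3\delta)$ are
disjoint, and put $Q=\CP^1\setminus\bigcup_j\overline\Delta(a_j,2\delta)$. If
$|a'_j-a_j|<\delta$ for all $j$, the inclusion of $Q$ in
$\CP^1\setminus\{a'_1,\dots,a'_b\}$ is a homotopy equivalence. By Riemann's
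existence theorem, restriction to $Q$ is then a bijection between the
isomorphism classes of $a'$-covers of degree $d$ and those of connected
unramified coverings of $Q$ of degree $d$. There are finitely many of the
latter. We fix an $a$-cover $f:C\to\CP^1$ of degree $d$, and construct a
surface for the $a'$-covers which agree with $f$ over $Q$.

Let $L$ be the total space of $\cO_{\CP^1}(b-1)$. Over $\C$ we use coordinates
$(z,w)$ in which its sections are the graphs $w=s(z)$ of the polynomials of
degree less than $b$. Let $V_r\subset L$ be the open disc bundle of radius $r$
for a Hermitian metric. We scale the metric so that $|w|<\delta$ on the part of
$V_3$ over the discs $\Delta(a_j,3\delta)$.

We define a branched covering $\Pi:Z\to V_3$ as follows. Over $Q$, it is the
pullback to $V_3$ of the covering $f^{-1}(Q)\to Q$. Each component of
$f^{-1}(\Delta(a_j,3\delta))$ has a coordinate $\xi$ in which $f=a_j+\xi^e$ for
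some $e\geq1$. To this component we associate the surface
\begin{equation}\label{epiece}
\{(z,w,\zeta)\mid(z,w)\in V_3,\ |z-a_j|<3\delta,\ \zeta^e=z-a_j-w\},
\end{equation}
which is smooth, with coordinates $(\zeta,w)$. Over the annulus
$2\delta<|z-a_j|<3\delta$ we glue it to the part already constructed by
\[
\zeta=\xi\Big(1-\frac w{z-a_j}\Big)^{1/e},
\]
using the principal branch of the root. We obtain a complex surface $Z$ with a
proper finite holomorphic map $\Pi$ onto $V_3$.

Let $\omega$ be a K\"ahler form on $L$. Let $\chi(z)$ be a smooth real function
with compact support in $\bigcup_j\Delta(a_j,3\delta)$ and equal to $1$ on the
discs $\Delta(a_j,2\delta)$. Define $\phi=\chi(z)|\zeta|^2$ on the pieces
\eqref{epiece}, and $\phi=0$ elsewhere. The form $\Pi^*\omega$ is semipositive.
Its nonzero null vectors are multiples of $\partial/\partial\zeta$ at points
where $\zeta=0$, and $i\partial\bar\partial\phi$ is positive on these vectors.
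Hence $\Pi^*\omega+\varepsilon\,i\partial\bar\partial\phi$ is positive on the
compact set $\Pi^{-1}(\overline V_2)$ for small $\varepsilon>0$. The part of
$\Pi^{-1}(V_2)$ over $Q$ is connected. We take as $Z_i$ the component of
$\Pi^{-1}(V_2)$ that contains it, and set
$F_i=Z_i\cap\Pi^{-1}(\overline V_1)$.

For $a'$ near $a$, let $s$ be the polynomial of degree less than $b$ with
\[
s(a'_j)=a'_j-a_j,\qquad j=1,\dots,b.
\]
It tends to $0$ as $a'\to a$. So, for $a'$ in a neighbourhood $U$ of $a$, we
have $|a'_j-a_j|<\delta$, the graph $\Gamma$ of $s$ lies in $V_1$, and $|s'|<1$
on the discs $\Delta(a_j,3\delta)$. Consider the compact curve
$C'=\Pi^{-1}(\Gamma)$. Over $Q$ it is a copy of $f^{-1}(Q)$. In a piece
\eqref{epiece} it is given by
\[
w=s(z),\qquad\zeta^e=z-s(z)-a_j.
\]
The function $z-s(z)-a_j$ is univalent on $\Delta(a_j,3\delta)$ and vanishes at
$a'_j$. Thus $C'$ is smooth, and its projection to $\CP^1$ is branched only
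over the points $a'_j$. Each component of $C'$ maps onto $\CP^1$, and the part
over $Q$ is connected. Hence $C'$ is connected and lies in $F_i$. It is the
source of the $a'$-cover which agrees with $f$ over $Q$.
\end{proof}

\begin{lem}\label{join}
Let $Z_1,Z_2,\dots$ be connected K\"ahler surfaces, and let
$F_j\subsetneq Z_j$ be closed subsets. There is a connected K\"ahler surface in
which an open neighbourhood of each $F_j$ embeds holomorphically, in such a way
that the image of $F_j$ is closed.
\end{lem}

\begin{proof}
In suitable coordinates centred at a point of $Z_j\setminus F_j$, the K\"ahler
form has a potential $|z|^2+R(z)$, with $R$ vanishing to third order. Let
$\chi$ be a cut-off function equal to $1$ near $0$, and replace $R(z)$ by
$(1-\chi(z/r))R(z)$. This changes the form by $O(r)$. For small $r$ we get a
K\"ahler form which is Euclidean near the point. After multiplying it by a
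constant, we may assume that $Z_j\setminus F_j$ contains a holomorphic and
isometric copy of the ball $\{|z|<4\}\subset\C^2$.

Let $H=\{|z|<1\}$. Choose unit vectors $e_j\in\C^2$ and numbers $0<\eta_j<1$
such that the balls $\{|z-e_j|^2<4\eta_j\}$ are pairwise disjoint. Put
\[
K_j=\{|z+e_j|\leq2-\eta_j\},\qquad H_j=H\setminus K_j,\qquad
Z'_j=Z_j\setminus K_j.
\]
Each $Z'_j$ is a connected neighbourhood of $F_j$, and each $H_j$ is nonempty.
The sets $H_j$ are pairwise disjoint, because for $z\in H_j$ we have
\[
|z-e_j|^2=2|z|^2+2-|z+e_j|^2<4\eta_j.
\]
Glue all the $Z'_j$ to a single copy of $H$, attaching $Z'_j$ along $H_j$. In
the resulting space the open sets $Z'_j$ are pairwise disjoint, and each
$H\cup Z'_j$ is isomorphic to an open subset of $Z_j$. Hence the space is
Hausdorff. It is a connected complex surface, and the K\"ahler forms agree on
the overlaps. The set $F_j$ is closed in $Z'_j$ and meets neither $H$ nor the
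other $Z'_i$, so it is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
Every compact Riemann surface is the source of an $a$-cover for some $a$. For
fixed $b$ and $d$, countably many of the neighbourhoods $U$ of
Lemma~\ref{covers} cover the set of points of $\C^b$ with distinct coordinates.
Thus there are countably many pairs $(Z_i,F_i)$ such that every compact Riemann
surface embeds in some $Z_i$ with image in $F_i$.

We add the pair $(X,h^{-1}(P))$ given by Theorem~\ref{main} for $n=1$. The
surface $X$ is K\"ahler, being Stein. Open Riemann surfaces are Stein by the
theorem of Behnke and Stein, so each of them is a closed submanifold of $X$
contained in $h^{-1}(P)$. Lemma~\ref{join}, applied to all these pairs, gives
the required surface.
\end{proof}

\end{document}
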